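\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\Hk}{\mathbb H_k}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Uniqueness of blow-ups at bipartite junctions]{Uniqueness of blow-ups at bipartite junctions of harmonic maps into trees and optimal partitions}
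\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider energy-minimizing maps into trees and spectral optimal partitions in any dimension. We prove that if one blow-up at a singular point is bipartite, that is, if its phases can be signed so as to form a harmonic polynomial, then the blow-up is unique. The nearby points of the same frequency are also bipartite and lie on a $C^1$ manifold. There is no restriction on the degree or on the singularities of the polynomial. The proof rests on a new {\L}ojasiewicz-type inequality for the Weiss energy, which we obtain from a Lipschitz stratification of the family of harmonic polynomials.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the uniqueness of blow-ups for maps from a domain $\Omega\subset\R^d$, $d\ge2$, into the tree
\[
\Sigma_N:=\{X\in[0,\infty)^N:\ X_iX_j=0\text{ for }i\ne j\}.
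\]
Given $\Lambda\ge0$, we denote by $\cS_\Lambda(\Omega)$ the class of non-zero maps $u\in H^1_{\rm loc}(\Omega;\Sigma_N)$ such that, for some constants $\lambda_i\in[0,\Lambda]$,
\begin{equation}\label{e:S}
-\Delta u_i\le\lambda_iu_i,\qquad
-\Delta\Big(u_i-\sum_{j\ne i}u_j\Big)\ge\lambda_iu_i-\sum_{j\ne i}\lambda_ju_j
\qquad(i=1,\dots,N).
\end{equation}
Energy-minimizing maps belong to $\cS_0$, and the eigenfunctions of a partition minimizing the sum of the first Dirichlet eigenvalues form an element of some $\cS_\Lambda$, see \cite{CTVa,CTVb}. We call the components $u_i$ \emph{phases}.

It is known from \cite{GS,CL07,CL08,TT,ST} that the interface $\{u=0\}$ is a smooth hypersurface near the points where the Almgren frequency $\gamma(u,x)$ equals $1$. The other points of the interface have frequency at least $3/2$ and form a closed set $\Sing(u)$ of dimension at most $d-2$; for its rectifiability see \cite{Alp,Dees}. At a point of the interface, the normalized rescalings of $u$ converge along subsequences to homogeneous elements of $\cS_0(\R^d)$, called \emph{blow-ups}.

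Whether the blow-up depends on the subsequence is a basic open problem for $d\ge3$; for $d=2$ see \cite{CTV03,CTVb}. Uniqueness at junctions was stated in \cite{CL10}, but Ognibene and Velichkov \cite{OV} found a missing term in that argument. They proved uniqueness at the triple junctions, which have frequency $3/2$, by an epiperimetric inequality. A recent preprint \cite{Tj} treats $T$-junctions. To our knowledge, the problem has remained open for $d\ge3$ even at quadruple junctions, where the modulus of the blow-up is $|x_1x_2|$. We solve it for the following class, which contains cones of every integer frequency.

\begin{definition}
A homogeneous $U\in\cS_0(\R^d)$ is \emph{bipartite} if there is $\sigma\in\{-1,1\}^N$ such that $\sigma_i=-\sigma_j$ whenever the phases $i$ and $j$ meet at a point of frequency $1$.
\end{definition}

In this case $\sigma\cdot U:=\sum_i\sigma_iU_i$ is locally Lipschitz and harmonic outside $\Sing(U)$. It therefore belongs to the space $\Hk$ of $k$-homogeneous harmonic polynomials, for some integer $k$. Conversely, every non-zero $P\in\Hk$, $k\ge1$, gives a bipartite cone, with one phase for each nodal domain. Our main result is the following.

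\begin{theorem}\label{t:main}
Let $u\in\cS_\Lambda(\Omega)$ and $x_0\in\Sing(u)$. Suppose that one blow-up of $u$ at $x_0$ is bipartite, with signs $\sigma$, and let $k=\gamma(u,x_0)$. Then there are $r_0,C>0$ such that the set
$K:=\{x\in\overline B_{r_0}(x_0):\gamma(u,x)\ge k\}$
has the following properties.
\begin{enumerate}
\item[\rm(i)] Every $x\in K$ has frequency $k$, and there is a $k$-homogeneous $U_x\in\cS_0(\R^d)$, with $0\ne\sigma\cdot U_x\in\Hk$, such that for $0<r<r_0$
\begin{equation}\label{e:rate}
\big\|r^{-k}u(x+r\,\cdot)-U_x\big\|_{L^2(\partial B_1)}\le C\exp\Big(-\tfrac18\big(\log\log\tfrac1r\big)^{1/4}\Big).
\end{equation}
In particular, the blow-up at $x$ is unique and depends continuously on $x\in K$.
\item[\rm(ii)] $K$ is contained in a $C^1$ manifold of dimension $\dim\{e\in\R^d:\partial_e(\sigma\cdot U_{x_0})\equiv0\}$.
\end{enumerate}
\end{theorem}

By the local finiteness theorem of Sun \cite{Sun}, this also applies to energy-minimizing maps into $\R$-trees. We do not treat non-bipartite blow-ups, such as the junction of five phases, and we do not claim that the rate \eqref{e:rate} is optimal.

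The closest result in another setting is the theorem of Garofalo and Petrosyan \cite{GP} on polynomial blow-ups in the thin obstacle problem, refined in \cite{CSV}. There the Laplacian of the solution has a sign and is supported on a fixed hyperplane, which gives a Monneau-type formula. Here two phases of equal sign may touch at every positive scale; for example, a quadruple junction may split into two triple ones. The function $v=\sigma\cdot u$ then fails to be harmonic along small interfaces of unknown position, and $\Delta v$ takes both signs. Simon's method \cite{Sim} does not apply directly, because the problem is not analytic and the cone may have non-isolated degenerate singularities. For multivalued harmonic functions, uniqueness at almost every branch point is proved in \cite{KW}.

The main ingredient in Theorem \ref{t:main} is an inequality for the Weiss energy
\[
W(r):=\frac1{r^{d+2k-2}}\int_{B_r}|\nabla u|^2-\frac k{r^{d+2k-1}}\int_{\partial B_r}|u|^2 .
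\]
We give $\Hk$ the norm of $L^2(\partial B_1)$ and set $A:=B_3\setminus\overline B_{1/4}$,
\[
D:=\Big(\Lambda+\int_A|x\cdot\nabla u-ku|^2\Big)^{1/2},\qquad
\Psi(t):=t\exp\Big(-\tfrac14\big(\log\tfrac1t\big)^{1/4}\Big),\quad\Psi(0):=0.
\]

\begin{theorem}[{\L}ojasiewicz-type inequality]\label{t:loj}
Let $k\ge2$ and $M\ge1$. There are $\eta,C>0$, depending on $d,N,k,M$, with the following property. Let $u\in\cS_\Lambda(B_4)$, $\sigma\in\{-1,1\}^N$ and $v=\sigma\cdot u$, and let $P$ be the $L^2(\partial B_1)$-projection of $v$ onto $\Hk$. If
\[
\|u\|_{H^1(B_4)}\le M,\qquad\|P\|\ge\tfrac12,\qquad\|v-P\|_{L^2(\partial B_1)}\le\eta,\qquad D\le\eta,
\]
then
\[
\|v-P\|^2_{H^1(A)}\le\Psi(D)\qquad\text{and}\qquad|W(1)|\le C\Psi(D).
\]
\end{theorem}

The bound $|W(1)|\le CD$ is elementary, and the gain contained in $\Psi$ is what yields uniqueness. As in \cite{OV}, we argue by contradiction and linearize the Weiss energy at the cone. In our case the energy of $v-P$ concentrates near the singular set of the cone, so the linearized problem gives no contradiction. We test the equation instead with a small polynomial $\xi\in\Hk$ such that the variation $P+\tau\xi$ enlarges all the regions of concentration at once. Testing against a change of the concentration scale is familiar from bubbling problems, see for instance \cite{MRS}. The difficulty here is that these regions have many different sizes, shapes and dimensions. Proposition \ref{p:euler} handles them simultaneously, using subanalytic preparation and Mostowski's Lipschitz stratifications.

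\subsection{Two consequences}
A blow-up depending on only two variables has modulus $cr^{m/2}|\cos(m\theta/2)|$ in suitable polar coordinates. If $m$ is even and the $m$ sectors carry different phases, alternating signs show that it is bipartite. For $m=4$ no hypothesis is needed, since adjacent sectors always carry different phases. Thus Theorem \ref{t:main} gives the following.

\begin{corollary}
Suppose that one blow-up of $u\in\cS_\Lambda(\Omega)$ at $x_0$ depends on two variables, and that it has either four sectors or $2k$ sectors with distinct phases, $k\ge3$. Then the blow-up at $x_0$ is unique, and the nearby points of the same frequency lie on a $(d-2)$-dimensional $C^1$ manifold.
\end{corollary}

The second consequence is a frequency gap around bipartite cones.

\begin{corollary}\label{c:gap}
Let $U_0$ be bipartite of degree $k\ge2$. Every homogeneous $U\in\cS_0(\R^d)$ sufficiently close to $U_0$ in $H^1(B_1)$ has degree $k$ and is bipartite.
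\end{corollary}

\subsection*{Organization of the paper}
Section \ref{s:prel} collects known facts and two lemmas on $\sigma\cdot u$. Section \ref{s:euler} deals only with polynomials and contains the construction of $\xi$. We prove Theorem \ref{t:loj} in Section \ref{s:loj}, and Theorem \ref{t:main} and Corollary \ref{c:gap} in Section \ref{s:uniq}.

\section{Preliminaries}\label{s:prel}

\subsection{Regularity and monotonicity}
We use the following standard facts about $u\in\cS_\Lambda$, see \cite{CTVb,CL07,TT,ST}.

\smallskip
(F1) For $\Lambda\le1$, $u$ is locally Lipschitz, with interior bounds depending on its $H^1$ norm. A sequence bounded in $H^1$, with $\Lambda\to0$, has a subsequence converging locally uniformly and strongly in $H^1_{\rm loc}$ to zero or to an element of $\cS_0$.

\smallskip
(F2) Let
\[
H(x,r):=r^{1-d}\int_{\partial B_r(x)}|u|^2,\qquad
\cN(x,r):=\frac{r^{2-d}}{H(x,r)}\int_{B_r(x)}\Big(|\nabla u|^2-\sum_i\lambda_iu_i^2\Big).
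\]
While $\Lambda r^2$ is small, $\partial_r\log H=2\cN/r$ and $e^{C\Lambda r^2}(1+\cN)$ is non-decreasing in $r$. The frequency $\gamma(u,x):=\cN(x,0^+)$ is upper semicontinuous. On $\{u=0\}$ it is either $1$ or at least $3/2$. The blow-ups at $x$ are the limits of $u(x+r\,\cdot)/H(x,r)^{1/2}$ along sequences $r\to0$. An element of $\cS_0$ with constant $\cN(0,\cdot)$ is homogeneous. If its degree is $1$, it has two phases $(e\cdot x)^\pm$.

\smallskip
(F3) Near a point of frequency $1$ there are exactly two phases. They are separated by a $C^{1,\alpha}$ hypersurface, on which their gradients have equal modulus. Moreover, $\cH^{d-1}(\Sing(u))=0$.

\subsection{The signed function}
Fix $\sigma$ and put $v=\sigma\cdot u$, so that $|v|=|u|$ and $\nabla v\otimes\nabla v=\sum_i\nabla u_i\otimes\nabla u_i$ almost everywhere. By \eqref{e:S}, the measures $\Delta u_i+\lambda_iu_i$ are non-negative and supported in $\{v=0\}$. Hence
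\[
\Delta v=\mu-f,\qquad\supp\mu\subset\{v=0\},\qquad|f|\le\Lambda|v|,
\]
where $f=\sum_i\sigma_i\lambda_iu_i$ and $|\mu|\le\Delta|v|+\Lambda|v|$. Testing with a cut-off gives
\begin{equation}\label{e:mass}
|\mu|(B_r(x))\le\frac Cr\int_{B_{2r}(x)}|\nabla v|+\Lambda\int_{B_{2r}(x)}|v|.
\end{equation}

Let $\mathbb T(v):=\nabla v\otimes\nabla v-\frac12|\nabla v|^2I$. By (F3), its normal component is continuous across the regular interface. Since $\mathbb T(v)$ is locally bounded, $\Sing(u)$ is removable, and
\begin{equation}\label{e:stat}
\int\mathbb T(v):\nabla\Phi=\int f\,\Phi\cdot\nabla v\qquad\text{for }\Phi\in C_c^\infty(\Omega;\R^d).
\end{equation}
From \eqref{e:stat} and $v\mu=0$ we have, for almost every $r$,
\begin{equation}\label{e:poh}
\begin{aligned}
(d-2)\int_{B_r}|\nabla v|^2&=r\int_{\partial B_r}\big(|\nabla_\tau v|^2-|\partial_rv|^2\big)-2\int_{B_r}f\,x\cdot\nabla v,\\
\int_{B_r}|\nabla v|^2&=\int_{\partial B_r}v\,\partial_rv+\int_{B_r}fv,
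\end{aligned}
\end{equation}
where $\nabla_\tau$ is the tangential gradient. With $u_r(x):=r^{-k}u(rx)$, these identities give the Weiss formula
\begin{equation}\label{e:weiss}
W'(r)=\frac2{r^{d+2k}}\int_{\partial B_r}|x\cdot\nabla u-ku|^2+O\big(\Lambda r\|u_r\|^2_{H^1(B_1)}\big).
\end{equation}

\begin{lemma}[Linearization of the Weiss energy]\label{l:lin}
Let $u\in\cS_\Lambda(B_4)$, $\Lambda\le1$, $\|u\|_{H^1(B_4)}\le M$, $P\in\Hk$ and $w=v-P$. For every bounded radial function $\psi$,
\[
\Big|\int_A\psi|\nabla w|^2-c_\psi W(1)\Big|\le C\big(D^2+\|w\|^2_{L^2(A)}\big),
\]
where $c_\psi=(d+2k-2)\int_{1/4}^3\psi(r)r^{d+2k-3}\,dr$ and $C=C(d,k,M,\psi)$.
\end{lemma}

\begin{proof}
Put $z=x\cdot\nabla v-kv$. For almost every $r\in(1/4,3)$, \eqref{e:poh} gives
\[
(d+2k-2)\,r^{d+2k-1}W(r)=\int_{\partial B_r}\big(r^2|\nabla_\tau v|^2-k(k+d-2)v^2-z^2\big)+O(\Lambda).
\]
Since $P$ is a spherical harmonic of degree $k$, we may replace $v$ by $w$ in the first two terms. Moreover, $r\partial_rw=kw+z$, and $W(r)=W(1)+O(D^2)$ by \eqref{e:weiss}. We conclude by integrating in $r$.
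\end{proof}

\begin{lemma}[Flat points]\label{l:flat}
There is $\eta_0=\eta_0(d,N)\in(0,1)$ such that the following holds. If $B_r(x)\Subset\Omega$, $\Lambda r^2\le\eta_0$ and
\[
\|\nabla v-b\|_{L^2(B_r(x))}\le3\eta_0|b|\,|B_r|^{1/2}
\]
for some $b\in\R^d\setminus\{0\}$, then $x\notin\supp\mu$.
\end{lemma}

\begin{proof}
Otherwise, after rescaling, we find a sequence with $\Lambda_n\to0$, $0\in\supp\mu_n$ and $v_n=a_n+x_1+o(1)$ in $H^1(B_1)$, for some constants $a_n$. By (F2), $\cN_n(0,1)\ge1-o(1)$. This forces $a_n\to0$, and then $\cN_n(0,r)\to1$ uniformly for $r\in(0,1]$. Thus the origin has frequency $1$ for large $n$. The two phases present there have equal signs, since otherwise $\mu_n$ would vanish near $0$ by \eqref{e:S}. The continuous function
\[
q_n(r):=\Big|\int_{\partial B_r}v_n\Big|\Big/\int_{\partial B_r}|v_n|
\]
therefore equals $1$ for small $r$, while $q_n(1)\to0$. Choose $r_n$ with $q_n(r_n)=1/2$. By (F1), (F2) and the compactness of the trace, the normalized rescalings at scale $r_n$ subconverge to a non-zero $1$-homogeneous solution. Its signed function is $e\cdot x$ or $\pm|e\cdot x|$. The quotient is then $0$ or $1$, a contradiction.
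\end{proof}

\section{Euler vector fields for harmonic polynomials}\label{s:euler}

For a harmonic polynomial $P$ of degree at most $k$, let
\[
Z_P:=\bigcup_{1\le|\alpha|,|\beta|\le k-1}\big\{\partial^\alpha P=\partial^\beta P=0,\ \ \nabla\partial^\alpha P\wedge\nabla\partial^\beta P\ne0\big\}.
\]
This is a semialgebraic family of sets of dimension at most $d-2$.

\begin{lemma}\label{l:Z}
If $P$ is not constant and $\sup_{B_r(x)}|\nabla P-\nabla P(x)|\ge\eta_0|\nabla P(x)|$, then $\dist(x,Z_P)\le Cr$, where $C=C(d,k,\eta_0)$. In particular, $\{\nabla P=0\}\subset\overline{Z_P}$ has dimension at most $d-2$.
\end{lemma}

\begin{proof}
We may assume $x=0$, $r=1$, $P(0)=0$ and $\|\nabla P\|_{L^2(B_1)}=1$. These polynomials form a compact set, and each has degree at least two. So each has a partial derivative $q$, possibly of order zero, of degree exactly two. The Hessian of $q$ is non-zero and traceless, so its rank is at least two. Two first derivatives of $q$ are therefore affine functions with independent gradients. They have a common zero, which persists under small perturbations of $P$. The bound follows by compactness.
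\end{proof}

In the rest of this section $P\in\Hk$ and $\|P\|\le M$. We fix $\delta\in(0,1)$ and $L\ge1/\delta$, and put
\[
\ell(t):=\frac1L\log\frac1{|t|},\qquad G(t):=t\,\ell(t),\qquad G(0):=0.
\]
The constants may depend on $d,k,M$, but not on $P,\delta,L$.

\begin{proposition}\label{p:euler}
There are $\xi\in\Hk$ and a continuous field $X\in H^1(B_3;\R^d)$ such that:
\begin{enumerate}
\item[\rm(a)] $\|\xi\|\le Ce^{-\delta L/2}$ and $|X|\le C\delta$;
\item[\rm(b)] $b\cdot(\nabla X)b-\frac12|b|^2\dive X\le C\delta|b|^2$ almost everywhere, for all $b\in\R^d$;
\item[\rm(c)] for all $x\in B_3$ and $z\in Z_P\cap B_3$,
\[
\big|\xi(x)+X(x)\cdot\nabla P(x)-G(P(x))\big|\le C\delta\big(|P(x)|+|x-z|\,|\nabla P(x)|\big).
\]
\end{enumerate}
\end{proposition}

Property (c) is an approximate Euler identity, valid at all points and scales. Property (b) will hold because $\nabla X$ is, up to $O(\delta)$, a sum of dilations in at least two directions.

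\subsection{Euler curves}
All subanalytic sets and functions below are globally subanalytic. A smooth curve $c(\tau)$, defined near $\tau=0$, is \emph{Euler for a function $g$} if either $g\circ c\equiv0$, or $g(c(0))\ne0$ and
\[
\frac d{d\tau}\Big|_{\tau=0}\log|g(c(\tau))|=\ell\big(g(c(0))\big)+O(\delta).
\]
This property passes to products and real powers. A curve which is Euler for the indicator of a set and starts in that set stays in it for small $\tau$.

\begin{lemma}\label{l:curves}
Fix finitely many subanalytic functions on $\Hk\times\R^m$. For every $P$ with $\|P\|\le M$ there is $\xi\in\Hk$, with $\|\xi\|\le Ce^{-\delta L/2}$, such that the following holds. For every $y\in\R^m$, there is a curve starting at $(P,y)$ which is Euler for all the functions and whose initial velocity has $\Hk$-component $\xi$. The constants depend only on $M$ and on the functions.
\end{lemma}

\begin{proof}
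We use induction on $m$.

\emph{The case $m=0$.} Decompose $\{\|P\|\le M\}$ into finitely many analytic cells, on each of which every function is analytic and satisfies $g=0$, $0<|g|\le1$ or $|g|>1$. On a given cell, discard the functions of the first type and invert those of the third. The joint graph $\Gamma$ of the resulting functions is bounded, subanalytic and open in its closure.

By uniformization and resolution of singularities \cite[Theorem 0.1 and Corollary 4.9]{BM}, $\overline\Gamma$ is the image of a compact analytic manifold under an analytic map such that, on the components meeting the preimage of $\Gamma$, each $g$ is locally a monomial times a unit. Cover the manifold by finitely many compact coordinate cubes of this kind, with $|t_i|<1$, and take a point $t$ above $P$. Move it on a straight line with velocity
\[
\dot t_i=t_i\,\ell(t_i)\quad\text{if }0<|t_i|\le e^{-\delta L},\qquad\dot t_i=0\quad\text{otherwise}.
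\]
Then $|\dot t|\le CL^{-1}e^{-\delta L/2}$, and $|\dot t_i/t_i-\ell(t_i)|\le\delta$ whenever $t_i\ne0$. The units contribute $O(1/L)$. The image curve stays in $\Gamma$ for small times, so its projection to $\Hk$ is Euler for each $g$. We let $\xi$ be the velocity of this projection.

\emph{The inductive step.} Write the variables as $(p,t)$, with $p\in\Hk\times\R^{m-1}$. The preparation theorem \cite{Par94,LR} (see also \cite{CM}) gives a finite decomposition into analytic cells of two types. A cell of the first type is the graph of an analytic function $\theta(p)$ over a base cell, and on it we write $g=a(p)$. A cell of the second type is an open band over a base cell. On it there is an analytic function $\theta(p)\ne t$ such that each of our functions has the form
\[
g=a(p)\,|t-\theta(p)|^q\,F(\varphi_1,\dots,\varphi_n),\qquad\varphi_i=a_i(p)\,|t-\theta(p)|^{q_i}.
\]
Here $a,a_i,\theta$ are subanalytic, the exponents are rational, the $\varphi_i$ are bounded, and $F$ is analytic and non-vanishing near the closure of their joint range.

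Apply the inductive hypothesis to all the functions $a,a_i$, extended by zero, and to the indicators of all the base cells. This gives $\xi$ and curves $p(\tau)$. Set
\[
t(\tau):=\theta(p(\tau))+(t-\theta(p))\exp\big(\tau\,\ell(t-\theta(p))\big),
\]
omitting the second term on cells of the first type. The curve stays in its cell for small $\tau$. On cells of the second type it is Euler for $a|t-\theta|^q$ and for the $\varphi_i$. Since the $\varphi_i$ are bounded, $|\dot\varphi_i|\le|G(\varphi_i)|+C\delta\le C\delta$. Thus $\frac d{d\tau}\log|F|$ and $\ell(F)$ are both $O(\delta)$, and the curve is Euler for $g$.
\end{proof}

\subsection{Lipschitz stratifications}
Identify $\R^d$ with $\R^d\times\{0\}\subset\R^{d+1}$. Fix a closed ball $Q\subset\R^{d+1}$, centered at $0$, which contains $B_3$ and the graphs over $B_3$ of all $P$ with $\|P\|\le M$.

We use the existence of Lipschitz stratifications \cite{Mos,Par88,Par94}, in the version with constants uniform in a parameter proved by Nguyen and Valette \cite{NV}. It gives closed sets
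\[
\emptyset=S^{-1}\subset S^0\subset\dots\subset S^{d+1}=Q,
\]
depending semialgebraically on $P$, with the following properties.

\smallskip
(L1) $\Gamma^j:=S^j\setminus S^{j-1}$ is empty or a $j$-dimensional $C^1$ manifold. The intersection of $Q$ with each of $\{0\}$, $Z_P$, $\R^d$ and the graph of $P$ is a union of connected components of the $\Gamma^j$.

\smallskip
(L2) For $x\in\Gamma^j$ put $T_x:=T_x\Gamma^j$, and call a field $V$ \emph{stratified} if $V(x)\in T_x$ on its domain. If $j\ge1$ and $F$ is closed with $S^{j-1}\subset F\subset S^j$, then every stratified $a$-Lipschitz field on $F$ extends to a stratified $Ca$-Lipschitz field on $Q$.

\smallskip
In particular, $0\in S^0$ and $Z_P\cap Q\subset S^{d-2}$. As for any semialgebraic family, the Cauchy--Crofton formula gives
\begin{equation}\label{e:area}
\cH^j(S^j\cap B_t(x))\le Ct^j.
\end{equation}
Let $\Pi_x$ be the orthogonal projection onto $T_x$, and $\Pi_x^\perp=I-\Pi_x$. Put $\rho_j(x):=\dist(x,S^j)$, with $\rho_{-1}=\infty$, and choose a nearest point $z_j(x)\in S^j$. It lies in $\Gamma^j$ if $\rho_j(x)<\rho_{j-1}(x)$. Applying (L2) on $S^{j-1}\cup\{z\}$ to fields vanishing on $S^{j-1}$, we get
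\begin{equation}\label{e:tilt}
\|\Pi_y^\perp\Pi_z\|\le C\frac{|y-z|}{\rho_{j-1}(z)}\qquad\text{for }z\in\Gamma^j,\ y\in Q.
\end{equation}
If also $y\in\Gamma^j$, the same bound holds for $\|\Pi_y-\Pi_z\|$.

Fix a small constant $c>0$, and suppose that $j\ge1$, $\rho:=\rho_{j-1}(x)>0$ and $\rho_j(x)\le c\rho$. The manifold $\Gamma^j$ is closed in $B_\rho(x)$. By \eqref{e:tilt}, $\Gamma^j\cap B_{10c\rho}(x)$ is therefore covered by disjoint graphs contained in $\Gamma^j$, defined over the disc of center $x$ and radius $20c\rho$ in $x+T_{z_j(x)}$. Their slope at a point $y$ is at most $C|y-z_j(x)|/\rho\le1/10$, and their number is bounded by \eqref{e:area}. We call them the \emph{$j$-sheets at $x$}. The $0$-sheets are the points of $S^0$. In particular, for $j\ge0$,
\begin{equation}\label{e:lower}
\cH^j(\Gamma^j\cap B_{2t}(x))\ge t^j/C\qquad\text{if }t>0\text{ and }\rho_j(x)\le t\le c\rho_{j-1}(x).
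\end{equation}

\begin{lemma}[Packing]\label{l:pack}
If the balls $B_{r_i}(y_i)$ are disjoint, $y_i\in S^{d-2}\cap B_t(y)$ and $r_i\le t$, then $\sum_ir_i^{d-2}\le Ct^{d-2}$.
\end{lemma}

\begin{proof}
Let $j(i)\le d-2$ be the least $j\ge0$ with $\rho_j(y_i)\le c^{j+1}r_i$. Applying \eqref{e:lower} at the scale $c^{j+1}r_i$, and then \eqref{e:area}, we get $\sum_{j(i)=j}r_i^j\le Ct^j$. Since $r_i\le t$, the claim follows by summing over $j$.
\end{proof}

\subsection{The model field}
For $x\in\R^{d+1}$ and $t>0$, define the orthogonal projection
\[
J(x,t):=\begin{cases}
\Pi_{z_j(x)}&\text{if }\rho_j(x)\le t<\rho_{j-1}(x),\quad0\le j\le d-2,\\
I&\text{if }t<\rho_{d-2}(x).
\end{cases}
\]
Integrals $\int_s^1$ are understood to be zero for $s>1$. We have
\begin{equation}\label{e:J}
\int_s^1\|\Pi_y^\perp J(x,t)\|\,\frac{dt}t\le C\qquad\text{if }y\in Q\text{ and }s=|x-y|\ge\rho_{d-2}(x).
\end{equation}
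Indeed, for $\max\{s,\rho_j(x)\}\le t<\rho_{j-1}(x)$ the norm is at most $Ct/\rho_{j-1}(x)$. This follows from \eqref{e:tilt} if $t\le\rho_{j-1}(x)/2$, and is trivial otherwise.

\begin{lemma}\label{l:Y}
There is a field $Y:\R^{d+1}\to\R^{d+1}$ such that $|Y|\le C/L$ and, for $s=|x-y|>0$,
\begin{equation}\label{e:Y}
Y(x)-Y(y)=\frac1L\int_s^1\big(I-J(x,t)\big)(x-y)\,\frac{dt}t+O(s/L).
\end{equation}
\end{lemma}

\begin{proof}
Take a radial $\phi\in C_c^\infty(B_3)$ on $\R^{d+1}$, with $\phi\ge0$ and $\phi=1$ on $B_2$. Take also a Lipschitz function $h$ with $h=1$ on $[0,1/2]$ and $h=0$ on $[1,\infty]$. Define
\[
Y_t(x):=\sum_{j=0}^{d-2}h\Big(\frac{\rho_j(x)}t\Big)\,h\Big(\frac t{c\rho_{j-1}(x)}\Big)\,
\frac{\int_{\Gamma^j}\phi(\frac{x-z}t)\,(x-z)\,d\cH^j(z)}{\int_{\Gamma^j}\phi(\frac{x-z}t)\,d\cH^j(z)},
\qquad Y:=\frac1L\int_0^1Y_t\,\frac{dt}t,
\]
where a term is zero if one of its cut-offs vanishes. By \eqref{e:area} and \eqref{e:lower}, $|Y_t|\le Ct$ and $Y_t$ is $C$-Lipschitz.

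Fix $x$. Consider the numbers $\rho_j(x)$ and the distances from $x$ to the $j$-sheets at $x$, when these are defined, for $0\le j\le d-2$. The positive ones form a set $\mathcal B$ of bounded cardinality. Hence
\[
\beta(t):=\sum_{a\in\mathcal B}\min\Big\{\frac at,\frac ta\Big\}\qquad\text{satisfies}\qquad\int_0^\infty\beta(t)\,\frac{dt}t\le C.
\]
We claim that, for $s\le t$,
\begin{equation}\label{e:DY}
\big\|\nabla Y_t-(I-J(x,t))\big\|\le C\big(\beta(t)+s/t\big)\qquad\text{almost everywhere in }B_s(x).
\end{equation}
We may assume that $\beta(t)+s/t$ is smaller than a fixed constant. If $t<\rho_{d-2}(x)$, then $Y_t=0$ in $B_s(x)$ and the claim holds. Otherwise there is $j$ with $\rho_j(x)\le\beta(t)t$ and $t\le\beta(t)\rho_{j-1}(x)$, the second condition being void for $j=0$. In $B_s(x)$ only the $j$-th term of $Y_t$ survives, and both its cut-offs equal $1$.

Every $j$-sheet meeting $B_{4t}(x)$ passes within $\beta(t)t$ of $x$. In this ball it is a graph over $x+T_{z_j(x)}$ of height $O(\beta(t)t)$ and slope $O(\beta(t))$. Replacing each such sheet by the plane thus changes the gradient of the quotient by $O(\beta(t))$. For the plane, with any multiplicity, the quotient at a point $y$ is exactly $\Pi^\perp_{z_j(x)}(y-x)$, because $\phi$ is radial. This proves \eqref{e:DY}.

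We obtain \eqref{e:Y} by integrating \eqref{e:DY} over $t\in(s,1)$ and using $|Y_t|\le Ct$ for $t<s$.
\end{proof}

\subsection{Proof of Proposition \ref{p:euler}}
We correct $Y$ by a field with Lipschitz constant $O(\delta)$.

\medskip\noindent\textbf{Step 1.} \emph{Velocities of finite sets.}
Take a $C^1$ cylindrical cell decomposition of $\Hk\times\R^{d+1}$ compatible with the families $\Gamma^j$ and with $\Hk\times\{0\}$. Apply Lemma \ref{l:curves} on $\Hk\times(\R^{d+1})^{d+1}$ to the following functions of $(P,x_1,\dots,x_{d+1})$:
\begin{itemize}
\item the indicators of the cells, evaluated at $(P,x_i)$;
\item the coordinates of the differences $x_i-x_j$;
\item the values $P(x_i')$, where $'$ denotes the projection onto $\R^d$.
\end{itemize}
This fixes $\xi$. It also assigns velocities $\dot x$ to the points of any subset of $Q$ with at most $d+1$ elements, in such a way that
\begin{align}
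\dot x-\dot y&=\ell(|x-y|)(x-y)+O(\delta|x-y|),\label{e:v1}\\
\xi(x')+\dot x'\cdot\nabla P(x')&=G(P(x'))+O(\delta|P(x')|).\label{e:v2}
\end{align}
In \eqref{e:v1} we used that $|g|\log(|x-y|/|g|)\le|x-y|$ for each coordinate $g$ of $x-y$.

The velocity $\dot x$ may depend on the finite set. However, $(\xi,\dot x)$ is always tangent to the cell of $(P,x)$. Two such velocities differ by a vector tangent to the fiber of this cell, which is contained in the stratum of $x$. So the affine space $\cV(x):=\dot x+T_x$ depends only on $x$, and $\cV(0)=\{0\}$.

On a given finite set put $U(x):=\dot x-Y(x)$. By \eqref{e:Y} and \eqref{e:v1}, with $s=|x-y|$,
\[
U(x)-U(y)=\frac1L\int_s^1J(x,t)(x-y)\,\frac{dt}t+O(\delta s).
\]
If $y=z_j(x)$, then $x-y\perp T_y$. Since $J$ is symmetric, \eqref{e:J} gives the two estimates
\begin{align}
|U(x)-U(y)|&\le C\delta|x-y|&&\text{if }y=z_j(x),\ j\le d-2,\label{e:U1}\\
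|\Pi_y^\perp(U(x)-U(y))|&\le C\delta|x-y|&&\text{if }x\in S^{d-2}.\label{e:U2}
\end{align}

\noindent\textbf{Step 2.} \emph{Comparison along a chain.}
Let $0\le j\le d-2$, and suppose that
\begin{equation}\label{e:Ej}
E\text{ is a $C\delta$-Lipschitz field on $Q$, and }Y(y)+E(y)\in\cV(y)\text{ for all }y\in S^j.
\end{equation}
Given $x\in Q$, define its chain by $y_j=z_j(x)$ and $y_{i-1}=z_{i-1}(y_i)$ for $i=j,\dots,1$. Consider velocities on any finite set as above containing $x$ and its chain. We claim that there is a stratified $C\delta$-Lipschitz field $V$ on $Q$ such that
\begin{equation}\label{e:chain}
|(U+V-E)(x)|\le C\delta\rho_j(x).
\end{equation}

We construct stratified $C\delta$-Lipschitz fields $V_i$ with $(U+V_i-E)(y_i)=0$. Since $\cV(y_0)$ is a point, we can take $V_0=0$. Given $V_{i-1}$, the vector $b:=(E-U-V_{i-1})(y_i)$ belongs to $T_{y_i}$, and $|b|\le C\delta\rho_{i-1}(y_i)$ by \eqref{e:U1}. By (L2), there is a stratified $C\delta$-Lipschitz field equal to $0$ on $S^{i-1}$ and to $b$ at $y_i$. Adding it to $V_{i-1}$ gives $V_i$. Finally, \eqref{e:chain} holds with $V=V_j$, again by \eqref{e:U1}.

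\medskip\noindent\textbf{Step 3.} \emph{Construction of the correction.}
We show by induction that \eqref{e:Ej} can be achieved for every $j\le d-2$. For $j=0$, it determines $E$ on $S^0$. This function is $C\delta$-Lipschitz by \eqref{e:U2}, and we extend it to $Q$.

Suppose that $E$ satisfies \eqref{e:Ej} with $j-1$ in place of $j$. Set $e=0$ on $S^{j-1}$ and
\[
e(x):=\Pi_x^\perp\big(b-Y(x)-E(x)\big)\qquad\text{for }x\in\Gamma^j,\ b\in\cV(x).
\]
This does not depend on $b$, and $|e|\le C\delta\rho_{j-1}$ by \eqref{e:chain}. To prove that $e$ is $C\delta$-Lipschitz on $S^j$, it remains to consider $x,y\in\Gamma^j$. Take velocities on the set formed by $x$, its chain and $y$. Let $V$ be given by Step 2, and put $R=U+V-E$. Since $V$ is stratified,
\[
e(x)-e(y)=(\Pi_x^\perp-\Pi_y^\perp)R(x)+\Pi_y^\perp\big(R(x)-R(y)\big).
\]
The first term is $O(\delta|x-y|)$ by \eqref{e:tilt} and \eqref{e:chain}, and so is the second by \eqref{e:U2}. Adding to $E$ a Lipschitz extension of $e$ completes the induction.

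\medskip\noindent\textbf{Step 4.} \emph{Conclusion.}
Let $E$ satisfy \eqref{e:Ej} with $j=d-2$, and define $X:=(Y+E)'$ on $B_3\subset\R^d$. Since $E(0)=-Y(0)$, we have (a).

By Lemma \ref{l:pack}, the set $B_3\cap\{\rho_{d-2}<t\}\subset\R^d$ has measure $O(t^2)$. So $\log\rho_{d-2}\in L^2(B_3)$, and \eqref{e:Y} shows that $X$ is continuous and belongs to $H^1(B_3)$. Letting $y\to x$ in \eqref{e:Y}, we get almost everywhere
\[
\nabla X(x)=\frac1L\int_{\rho_{d-2}(x)}^1K(x,t)\,\frac{dt}t+O(\delta),
\]
where $K(x,t)$ is the compression of $I-J(x,t)$ to $\R^d$. In this range $I-J$ is an orthogonal projection of rank at least $3$. Hence $0\le K\le I$ and $\operatorname{tr}K\ge2$, which gives (b).

Now let $x\in B_3$, and let $V$ be as in \eqref{e:chain}. By (L1), $V$ is tangent to $\R^d$ at $x$, and to the graph of $P$ at $q=(x,P(x))$. Thus
\[
|V'(q)\cdot\nabla P(x)|=|V_{d+1}(q)-V_{d+1}(x)|\le C\delta|P(x)|,
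\]
where $V_{d+1}$ is the last coordinate of $V$. Since $\nabla P$ is bounded, also $|V'(x)\cdot\nabla P(x)|\le C\delta|P(x)|$. By \eqref{e:chain},
\[
X(x)=\dot x'+V'(x)+O(\delta\rho_{d-2}(x)).
\]
Together with \eqref{e:v2} and $Z_P\cap B_3\subset S^{d-2}$, this proves (c).\qed

\section{The {\L}ojasiewicz-type inequality at bipartite cones}\label{s:loj}

\begin{proof}[\bf Proof of Theorem \ref{t:loj}]
By Lemma \ref{l:lin}, the second inequality follows from the first. Suppose that the first fails along a sequence with $\eta\to0$. We omit the index, take $\sigma$ to be fixed, and set
\[
w:=v-P,\qquad\eps:=\|w\|_{H^1(A)},\qquad\text{so that}\qquad\Psi(D)<\eps^2.
\]
By (F1), along a subsequence the functions $v$ are uniformly Lipschitz in $B_3$ and converge in $H^1(A)$. The limit is $k$-homogeneous in $A$, so it coincides there with $P_\infty:=\lim P\ne0$. In particular, $\eps\to0$. We put
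\[
L:=\log\frac1\eps,\qquad\delta:=L^{-3/4}.
\]
If $D\ge\eps^2$, then $\log(1/D)\le2L$. Since $2^{1/4}/4<1/3$, in all cases
\begin{equation}\label{e:D}
D\le\eps^2\exp\big(\tfrac13L^{1/4}\big),\qquad\Lambda\le D^2=o(\eps^2).
\end{equation}
Let $\xi$ and $X$ be given by Proposition \ref{p:euler}. Fix a non-zero smooth radial function $\chi\ge0$ supported in $\{1\le|x|\le2\}$. We will obtain incompatible bounds for $\int\chi\xi\,d\mu$.

\medskip\noindent\textbf{Step 1.} \emph{The energy concentrates.}
Let $w_\infty$ be a weak limit of $w/\eps$ in $H^1(A)$. By \eqref{e:D}, it is $k$-homogeneous. By Lemma \ref{l:flat}, $\mu$ eventually vanishes on every compact subset of $A\cap\{\nabla P_\infty\ne0\}$. Thus $w_\infty$ is harmonic outside an algebraic set of dimension at most $d-2$. This set has zero capacity, so $w_\infty\in\Hk$. But $w_\infty$ is orthogonal to $\Hk$ on $\partial B_1$, and therefore $w_\infty=0$. Using Lemma \ref{l:lin}, first with $\psi=1$ and then with $\psi=\chi$, we conclude that
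\begin{equation}\label{e:conc}
\|w\|_{L^2(A)}=o(\eps),\qquad\int\chi|\nabla w|^2\ge c_0\eps^2,
\end{equation}
for some $c_0>0$. The uniform Lipschitz bound also gives
\begin{equation}\label{e:sup}
|w|\le C\eps^{2/(d+2)}\qquad\text{on }\supp\chi.
\end{equation}

\noindent\textbf{Step 2.} \emph{The upper bound.}
Since $\xi\in\Hk$, integration by parts gives
\[
\int\chi\xi\,d\mu=-\int\frac{\partial_r\chi}{|x|}\,\xi\,(x\cdot\nabla v-kv)+\int\chi\xi f=O(D\|\xi\|).
\]
We have $\|\xi\|\le C\exp(-\frac12L^{1/4})$, so \eqref{e:D} implies
\begin{equation}\label{e:upper}
\int\chi\xi\,d\mu=o(\eps^2).
\end{equation}

\noindent\textbf{Step 3.} \emph{The error in the Euler identity.}
Put $R:=\xi+X\cdot\nabla P-G(P)$. We claim that
\begin{equation}\label{e:err}
\int\chi|R|\,d|\mu|\le C\delta L^{1/2}\eps^2=o(\eps^2).
\end{equation}
By \eqref{e:mass}, $|\mu|(B_r(x))\le Cr^{d-1}$ for $x\in\supp\chi$ and small $r$. So $\{\nabla P=0\}$ is negligible, and it suffices to integrate over
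\[
F:=\supp\mu\cap\supp\chi\cap\{\nabla P\ne0\}.
\]
For $x\in F$, define
\[
r(x):=\sup\Big\{r\in(0,\tfrac12]:\ \|\nabla w\|_{L^2(B_r(x))}\ge\eta_0\|\nabla P\|_{L^2(B_r(x))}\Big\}.
\]
If a radius $r\le1/2$ does not belong to this set, then
\[
\sup_{B_r(x)}|\nabla P-\nabla P(x)|\ge\eta_0|\nabla P(x)|,
\]
since otherwise Lemma \ref{l:flat} would give $x\notin\supp\mu$. In particular, $r(x)>0$. Also $r(x)\to0$ uniformly, because $\int_{B_r(x)}|\nabla P|^2\ge r^{d+2k-2}/C$. Taking $r=2r(x)$ in Lemma \ref{l:Z}, we find a point $z(x)\in Z_P\cap B_3$ with $|x-z(x)|\le C_0r(x)$, where $C_0\ge1$.

By Vitali's lemma, there are points $x_i\in F$, with $r_i=r(x_i)$, such that the balls $B_{2C_0r_i}(x_i)$ are disjoint and the balls $B_i^*:=B_{10C_0r_i}(x_i)$ cover $F$. Put
\[
B_i':=B_{r_i}(x_i),\qquad e_i:=\|\nabla w\|_{L^2(B_i')},\qquad m_i:=r_i^{-1}\|w\|_{L^2(B_i')}.
\]
Then $\sum_ie_i^2\le\eps^2$. The maximality of $r_i$ and the equivalence of norms on polynomials give
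\[
\|\nabla v\|_{L^2(2B_i^*)}+r_i^{d/2}\sup_{B_i^*}|\nabla P|\le C\|\nabla P\|_{L^2(B_i')}\le Ce_i.
\]
Since $v(x_i)=0$, we have $\cN(x_i,r_i)\ge1/2$ by (F2). The Poincar\'e inequality then gives $\|v\|_{L^2(B_i')}\le Cr_ie_i$. By the mean value property of $P=v-w$, it follows that $|P(x_i)|\le Cr_i^{1-d/2}(e_i+m_i)$. Proposition \ref{p:euler}(c) and \eqref{e:mass} now yield
\begin{equation}\label{e:local}
\sup_{B_i^*}|R|\le C\delta\min\big\{1,\,r_i^{1-d/2}(e_i+m_i)\big\},\qquad
|\mu|(B_i^*)\le Cr_i^{d/2-1}e_i+C\Lambda r_i^d.
\end{equation}

Lemma \ref{l:pack} applies to the disjoint balls $B_{r_i}(z(x_i))$. The indices with $r_i<\eps^2$ therefore contribute at most $C\delta\sum r_i^{d-1}\le C\delta\eps^2$ to \eqref{e:err}. For the remaining ones, set
\[
g:=\sum_{r_i\ge\eps^2}r_i^{-2}\,1_{B_i'}.
\]
On any ball of radius $t$, the terms with $r_i>t$ have sum at most $t^{-2}$, and the integral of those with $r_i\le t$ is controlled by Lemma \ref{l:pack}. Since also $g\le\eps^{-4}$, we get
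\[
\int_{B_t(y)}g\le Ct^{d-2}\min\{1,t^2\eps^{-4}\}.
\]
Hence the solution $h\in H^1_0(B_4)$ of $-\Delta h=g$ satisfies
\[
0\le h\le C\int_0^9\min\{1,t^2\eps^{-4}\}\,\frac{dt}t\le CL.
\]
Testing its equation with $\varphi^2/(1+h)$ gives $\int g\varphi^2\le CL\int|\nabla\varphi|^2$ for Lipschitz $\varphi$ with compact support in $B_4$. We take for $\varphi$ the product of $w$ with a cut-off supported in $A$ and equal to $1$ on $\{1/2\le|x|\le5/2\}$. This gives $\sum_{r_i\ge\eps^2}m_i^2\le CL\eps^2$. By \eqref{e:local} and Cauchy--Schwarz, these indices contribute at most
\[
C\delta\sum_{r_i\ge\eps^2}e_i(e_i+m_i)+C\delta\Lambda\le C\delta L^{1/2}\eps^2.
\]
This proves \eqref{e:err}.

\medskip\noindent\textbf{Step 4.} \emph{The lower bound.}
Since $P$ is harmonic, we have $\dive\big(\mathbb T(v)-\mathbb T(w)\big)=\nabla P\,\Delta w$ in the sense of distributions. Thus \eqref{e:stat} gives
\[
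\int\Phi\cdot\nabla P\,d\mu=\int\mathbb T(w):\nabla\Phi+O(\Lambda\|\Phi\|_\infty)\qquad\text{for }\Phi\in C_c^\infty(A;\R^d).
\]
By mollification, this holds for $\Phi=\chi X$. Proposition \ref{p:euler}(a),(b) then imply
\begin{equation}\label{e:inner}
\int\chi X\cdot\nabla P\,d\mu\le C\delta\eps^2+C\Lambda=o(\eps^2).
\end{equation}

On $\supp\mu$ we have $P=-w$, and so $G(P)=-G(w)$. For $n\ge1$, the function $G_n(t):=t\min\{\ell(t),n\}$ is Lipschitz on $[-1,1]$. By \eqref{e:sup}, on the range of $w$ over $\supp\chi$ it satisfies
\[
G_n'(t)\ge\frac1{d+2},\qquad|G_n(t)|\le2|t|+2\eps^2.
\]
Therefore, by \eqref{e:conc},
\begin{align*}
-\int\chi G_n(w)\,d\mu&=\int\chi G_n'(w)|\nabla w|^2+\int G_n(w)\nabla\chi\cdot\nabla w+O(\Lambda)\\
&\ge\frac{c_0}{d+2}\,\eps^2-o(\eps^2),
\end{align*}
uniformly in $n$. Letting $n\to\infty$, we get the same lower bound for $\int\chi G(P)\,d\mu$. Since $\xi=G(P)-X\cdot\nabla P+R$, the estimates \eqref{e:err} and \eqref{e:inner} give
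\[
\int\chi\xi\,d\mu\ge\frac{c_0}{d+2}\,\eps^2-o(\eps^2).
\]
This contradicts \eqref{e:upper}.
\end{proof}

\section{Uniqueness of the blow-up and structure of the junction set}\label{s:uniq}

The passage from a {\L}ojasiewicz inequality to convergence follows the usual scheme \cite{Sim,CoM}. We give the details because the gain in $\Psi$ is weaker than a power.

\begin{proof}[\bf Proof of Theorem \ref{t:main}]
Let $U$ be the bipartite blow-up and $P_0=\sigma\cdot U\in\Hk$, so that $\|P_0\|=1$ and $k\ge2$.

\medskip\noindent\textbf{Step 1.} \emph{Normalization.}
Let $\eta'>0$ be small. We can choose a radius $\bar r$ in the blow-up sequence and a neighborhood of $x_0$ such that, for every $x$ in this neighborhood, the map $u(x+\bar r\,\cdot)/H(x_0,\bar r)^{1/2}$ belongs to $\cS_{\eta'}(B_5)$ and is $\eta'$-close to $U$ in $H^1(B_4)$. Fix such a point with $\gamma(u,x)\ge k$. In Steps 1 and 2 we denote the rescaled map by $u$ and take $\Lambda=\eta'$.

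By (F2), $k-C\Lambda r^2\le\cN(0,r)\le k+1$ for $r\le4$. Integrating $\partial_r\log H$, we obtain $\|u_r\|_{H^1(B_4)}\le M$ for all $r\le1$, with $M=M(d,k)$. Let $\eta$ be the corresponding constant of Theorem \ref{t:loj}.

By \eqref{e:weiss}, $\widetilde W(r):=W(r)+C_1\Lambda r^2$ is non-decreasing on $(0,3]$ if $C_1$ is large. It is non-negative, because the frequency at the origin is at least $k$. Put
\[
r_j:=12^{-j},\qquad a_j:=\widetilde W(3r_j),\qquad
D_j^2:=\Lambda r_j^2+\int_A|x\cdot\nabla u_{r_j}-ku_{r_j}|^2.
\]
Then $a_0\le C\eta'$. Increasing $C_1$ if necessary, \eqref{e:weiss} and integration along rays give
\begin{equation}\label{e:step}
D_j^2\le C(a_j-a_{j+1}),\qquad
\|u_r-u_s\|_{L^2(\partial B_1)}\le CD_j\quad\text{for }r,s\in[3r_{j+1},3r_j].
\end{equation}
In particular, all the $D_j$ are at most $\eta$ if $\eta'$ is small.

\medskip\noindent\textbf{Step 2.} \emph{Convergence.}
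Call $j$ \emph{good} if $\|\sigma\cdot u_{r_j}-P_0\|_{L^2(\partial B_1)}\le\min\{\eta,1/2\}$. For such $j$, Theorem \ref{t:loj} applies to $u_{r_j}$ and gives
\begin{equation}\label{e:rec}
a_{j+1}\le\widetilde W(r_j)\le C\Psi(D_j).
\end{equation}
Near $0$, the function
\[
\theta(t):=\frac1t\exp\Big(-\tfrac16\big(\log\tfrac1t\big)^{1/4}\Big)
\]
is integrable, decreasing and larger than $t^{-1/2}$. We claim that, for good $j$,
\begin{equation}\label{e:length}
D_j\le C(a_j-a_{j+1})\,\theta(a_j)\le C\int_{a_{j+1}}^{a_j}\theta(t)\,dt.
\end{equation}
If $a_{j+1}\le a_j/2$, this follows from $D_j\le Ca_j^{1/2}$. Otherwise, \eqref{e:rec} and $\log(1/D_j)\ge\frac13\log(1/a_j)$ give $1\le CD_j\theta(a_j)$. Multiplying by $D_j$ and using \eqref{e:step}, we again get \eqref{e:length}.

The index $0$ is good. If $0,\dots,j$ are good, then \eqref{e:step} and \eqref{e:length} give
\[
\|u_{r_{j+1}}-u\|_{L^2(\partial B_1)}\le C\int_0^{a_0}\theta(t)\,dt+Ca_0^{1/2}.
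\]
For $\eta'$ small, it follows by induction that all indices are good. Hence $u_r$ converges in $L^2(\partial B_1)$ to a non-zero limit as $r\to0$, and the frequency is exactly $k$. The signed function of the limit belongs to $\Hk$, by the first inequality of Theorem \ref{t:loj}.

Finally, \eqref{e:step} and \eqref{e:rec} give $a_{j+1}^2\le C(a_j-a_{j+1})$, so $a_j\le C/j$. Thus
\[
\sum_{i\ge j}D_i\le C\int_0^{a_j}\theta(t)\,dt\le C\exp\big(-\tfrac17(\log j)^{1/4}\big).
\]
Scaling back, we obtain \eqref{e:rate}, uniformly in $x\in K$. The map $x\mapsto U_x$ is a uniform limit of continuous maps, which completes the proof of (i).

\medskip\noindent\textbf{Step 3.} \emph{The $C^1$ manifold.}
We argue as in \cite{GP}. The set $K$ is compact by (F2). For $x\in K$ put $p_x:=\sigma\cdot U_x(\cdot-x)$. If $x,y\in K$ and $r=|x-y|$, then \eqref{e:rate} gives $\|p_x-p_y\|_{L^2(B_r(x))}=o(r^{k+d/2})$, uniformly as $r\to0$. Therefore
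\[
|\partial^\alpha(p_x-p_y)(x)|=o(r^{k-|\alpha|})\qquad\text{for }|\alpha|\le k.
\]
By Whitney's extension theorem, there is $F\in C^k(\R^d)$ with Taylor polynomial $p_x$ at every $x\in K$. The $C^1$ map $\nabla^{k-1}F$ vanishes on $K$, and the kernel of its differential at $x_0$ is $\{e:\partial_ep_{x_0}\equiv0\}$. The implicit function theorem gives (ii), after reducing the radius in the definition of $K$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{c:gap}]
Normalize $\|U_0\|_{L^2(\partial B_1)}=1$, and let $\sigma$ be the signs of $U_0$. The degree $\gamma=\cN(0,1)$ of $U$ is close to $k$, so Theorem \ref{t:loj} applies to $U$ with $\Lambda=0$. Both $D$ and $|W(1)|$ are comparable to $|\gamma-k|$. Since $\Psi(D)=o(D)$ as $D\to0$, the inequality $|W(1)|\le C\Psi(D)$ forces $\gamma=k$. Then $D=0$, and the first inequality of Theorem \ref{t:loj} gives $\sigma\cdot U\in\Hk$. Hence $U$ is bipartite.
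\end{proof}

\end{document}
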